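# Algebraic independence of the Laplace spectrum and eigenfunctions of hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-zero Laplace eigenvalues of a generic closed hyperbolic surface of any genus $g\ge2$ are simple and algebraically independent over $\mathbb Q$. In particular, the zeros of the Selberg zeta function generically satisfy the linear independence hypothesis. We also prove that pointwise products of eigenfunctions are linearly independent on every closed hyperbolic surface. The proof of the first result pinches geodesics and exchanges eigenvalues by analytic continuation.

## 1. Introduction

Theorems on generic spectra are usually proved with an infinite supply of perturbations. This is how Uhlenbeck [Uh] showed that a generic metric has simple Laplace spectrum. It is also how Fürst, Hekkelman and Leimbach [FHL] recently showed that its non-zero eigenvalues are linearly independent over $\mathbb Q$, and that the products of its eigenfunctions are linearly independent.

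These theorems say nothing about hyperbolic surfaces, whose spectra are the central examples in number theory and quantum chaos [Sa2]. In genus $g$ such surfaces form the Teichmüller space $\mathcal T_g$, so only $6g-6$ parameters are available to move infinitely many eigenvalues. We have not found even the analogue of Uhlenbeck's theorem for $\mathcal T_g$ in the literature.

In this paper we show that all of these conclusions hold in constant curvature. Identify $\mathcal T_g$ with a convex open subset of $\mathbb R^{6g-6}$ by Fenchel–Nielsen coordinates. Call a property *generic* if it fails only on a meagre set of measure zero.

**Main Theorem.** *Let $g\geq2$. For $X\in\mathcal T_g$, let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the Laplace eigenvalues, repeated with multiplicity, and let $u_0,u_1,\dots$ be a real orthonormal basis of eigenfunctions.*

1. *For generic $X$, the numbers $\lambda_1,\lambda_2,\dots$ are algebraically independent over $\mathbb Q$. In particular, the spectrum is simple.*
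2. *For every $X$, the finite products $\prod_{j\ge1}u_j^{\alpha_j}$ are linearly independent over $\mathbb C$.*

**Remark 1.** In (1), $\mathbb Q$ can be replaced by any fixed countable subfield of $\mathbb C$. Polynomials cannot be replaced by arbitrary analytic germs, since any $6g-5$ eigenvalues satisfy an analytic relation on some open set. So (1) cannot be proved by moving eigenvalues independently, as is done in [FHL].

**Corollary 2.**

1. *For generic $X\in\mathcal T_g$, the zeros of the Selberg zeta function on $\operatorname{Re}s=\frac12$ are simple, and their positive ordinates are algebraically independent over $\mathbb Q$.*
2. *For every $X\in\mathcal T_g$ and every spectral projection $P$ of finite rank $n$, the space $P\,C(X)\,P$ consists of all complex symmetric $n\times n$ matrices.*

*Proof.* The zeros are $\frac12\pm i\sqrt{\lambda_j-1/4}$ for $\lambda_j\geq\frac14$, which gives (1). For (2), argue as in [FHL]: the matrix entries $f\mapsto\int fu_iu_j$, $i\le j$, are linearly independent functionals. ∎

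The first statement contains the analogue of the linear independence hypothesis for $L$-functions [RS]. The second holds for explicit manifolds, whereas the corresponding result in [FHL] is generic. We do not obtain an explicit surface satisfying part (1) of the Main Theorem.

The closest results in finite-dimensional families are those of Hillairet and Judge on generic simplicity for polygons and triangles [HJ1, HJ2]. Like them, we follow analytic eigenvalue branches into a degeneration. For hyperbolic surfaces this approach is due to Wolpert [Wo1] and Judge [Ju].

The obstacle is that branches may converge to cusp forms of the limit surface, whose multiplicities are unknown. Phillips and Sarnak predicted that cusp forms are generically scarce [PS, Sa2]. The results in that direction in [PS, Wo2] need multiplicity hypotheses, and the unconditional theorem of [HJ3] concerns triangles. We therefore prove the one case that we need as a tool, that of four-punctured spheres.

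Several ideas have other sources.

- Permuting eigenvalues by analytic continuation goes back to Bender and Wu [BW]; see also [EG].
- The limit in Section 3.1 is modelled on the geometric limits of Kerckhoff and Thurston [KT]. Our use of the Stokes phenomenon there is inspired by Ramis's density theorem in differential Galois theory.
- Complexified eigenfunctions were used to study products in [Sa1, BR].

### Outline of the proof

By analyticity, it suffices to find one surface violating a given polynomial relation. We pinch $2g-2$ geodesics $\gamma$, with lengths $e^{-c_\gamma L}$, so that the surface falls into four-punctured spheres as $L\to\infty$.

We choose these spheres to have no cusp forms. Each eigenvalue branch is then either exponentially small or lives in one neck, where it equals $\frac14+(\pi j/c_\gamma L)^2+\cdots$. A relation between eigenvalues gives a relation between these series in $1/L$.

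When $c_{\gamma'}/c_\gamma=k/j$, the $j$-th level of $\gamma$ meets the $k$-th level of $\gamma'$. Continuing around this crossing replaces one series in the relation and keeps all the others. Since $k$ can be chosen in infinitely many ways, we obtain a polynomial with infinitely many roots.

Part (2) has a separate proof, in Section 3.4.

### Standing assumptions and notation

Surfaces are oriented, $\Delta\ge0$, and $\lambda=s(1-s)$. Each cusp $p$ has coordinates $(\theta,y)\in\mathbb R/\mathbb Z\times[1,\infty)$ and metric $y^{-2}(d\theta^2+dy^2)$. The Fourier coefficients $u^p_k(y)$ of a function $u$ are its *modes*.

A *solution* on a cusped surface is a function of polynomial growth in $y$ with $\Delta u=\lambda u$. For $s\ne\frac12$, its zero modes are $\alpha_py^s+\beta_py^{1-s}$. A *cusp form* is a non-zero solution whose zero modes all vanish. The letters $C$ and $\vartheta$ denote large and small positive constants.

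## 2. Preliminaries

### 2.1. Known results

The Eisenstein series $E_p(s)$ are meromorphic families of solutions, regular on $\operatorname{Re}s=\frac12$, with zero modes $\delta_{pq}y^s+\Phi_{pq}(s)y^{1-s}$. By Green's formula, the Wronskians of the zero modes of two solutions with the same $\lambda$ sum to zero. So the dimension of the space of solutions modulo cusp forms is at most the number of cusps. It follows that the $E_p(s)$ form a basis of solutions for $s$ outside a discrete set, and that every solution with $\lambda>\frac14$ has $\beta=\Phi(s)\alpha$.

We also use the following facts.

**(F1)** [Hu, Ot] A cusp form on a surface of genus zero has $\lambda>\frac14$.

**(F2)** [He, Ch. 11] Let $\Phi_1$ be the scattering coefficient of the modular group. It has no poles in $(\frac12,1)$, and $\Phi_1(\frac12)=-1$. The group $\Gamma_0(4)$ uniformises the thrice-punctured sphere, and
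$$\Phi_{pp}=\Phi_1\frac{2^{1-2s}}{2^{2s}-1},\qquad \Phi_{pq}=\Phi_1\frac{1-2^{1-2s}}{2^{2s}-1}\quad(p\ne q).$$
For $p\ne q$, no mode of $E_q$ at $p$ vanishes identically in $s$: it is given by a Dirichlet series of Ramanujan sums over odd moduli, with first term $1$. The group $\Gamma_0(6)$ uniformises a four-punctured sphere, with cusps labelled $1,2,3,6$, and
$$\Phi=\Phi_1\,N_2\otimes N_3,\qquad N_l=\frac1{l^{2s}-1}\begin{pmatrix}l-1&l^s-l^{1-s}\\ l^s-l^{1-s}&l-1\end{pmatrix}.$$

In both cases $\Phi(\frac12)=-I$. By (F1), $E_p(\frac12)=0$, and the derivatives $\partial_sE_p(\frac12)$ form a basis of solutions at $\lambda=\frac14$. Their zero modes are
$$\sqrt y\,\big(2\delta_{pq}\log y+\Phi'_{pq}(\tfrac12)\big).\tag{1}$$

**(F3)** [SWY] On $\mathcal T_g$, for $1\le i\le 2g-3$, the eigenvalue $\lambda_i$ is comparable to the least total length of disjoint simple closed geodesics cutting the surface into $i+1$ components. The constants depend only on $g$.

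**(F4)** On a closed hyperbolic surface, the probability measures on closed orbits of the geodesic flow are weak-$*$ dense among invariant probability measures [Si]. A smooth function on the surface that integrates to zero over every closed geodesic vanishes [GK].

### 2.2. Perturbation theory

Let $X_0$ be a disjoint union of punctured hyperbolic spheres. Group some of its cusps into pairs $\gamma$, called *necks*, and call the other cusps *free*. For $\ell>0$ put
$$\varepsilon=\ell^2,\qquad T=\pi/\ell,\qquad V_\varepsilon(y)=\frac{\varepsilon}{\sin^2(\sqrt\varepsilon\,y)}.$$
The metric $V_\varepsilon(y)(d\theta^2+dy^2)$ is hyperbolic and analytic in $\varepsilon$. At $\varepsilon=0$ it is the cusp metric. For $\varepsilon>0$ it has a closed geodesic of length $\ell$ at $y=T/2$.

**Lemma 3.**

1. *Near any point of a Teichmüller space, the surfaces are represented by an analytic family of metrics that is constant in the cusps for $y\geq2$.*
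2. *On $X_0$ truncated at $y=3$ there is an analytic family of hyperbolic metrics, indexed by $(\varepsilon_\gamma)$ near $0$, that deforms the given metric. For $y\geq2$ it is constant in the free cusps and equals $V_{\varepsilon_\gamma}(d\theta^2+dy^2)$ in the cusps of $\gamma$.*

*Proof.* We first need an analytic family of holonomy representations with the prescribed peripheral conjugacy classes. In (1), Fenchel–Nielsen coordinates provide it.

In (2), each component has peripheral generators with $C_1\cdots C_n=1$. Deform each $C_i$ to the holonomy of its model annulus. Since $C_1$ and $C_2$ have different centralisers, $(h_1,h_2)\mapsto h_1C_1h_1^{-1}h_2C_2h_2^{-1}$ is a submersion at $(1,1)$. The implicit function theorem therefore restores the relation by conjugating $C_1$ and $C_2$.

Now cover the truncated surface by the model annuli and by finitely many discs disjoint from $\{y\ge2\}$. Over each of these sets, deform the developing map analytically and equivariantly. Glue these maps with a partition of unity, taking barycentres in the hyperboloid model. The result is an equivariant immersion for parameters near the initial one. Pull back the hyperbolic metric. ∎

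Extend the metrics in (2) by the same formulas, and glue the two cusps of each neck by
$$(\theta',y')=(\tau_\gamma-\theta,\;T_\gamma-y).$$
This gives a complete hyperbolic surface $X(\ell,\tau)$.

When there are cusps we use the pseudo-Laplacian, defined by the Dirichlet form on functions whose zero modes vanish for $y\ge3$. It has compact resolvent [CdV]. The cusp forms are those of its eigenfunctions whose zero modes also vanish for $2\le y\le3$.

Along an analytic family of metrics over an interval, constant in the cusps, this operator has an orthonormal eigenbasis that is analytic on the whole interval [Ka, VII.3.9 and VII.4.22]. The same holds for the Laplacian of a closed surface. We call the corresponding eigenvalues *branches*.

For a polynomial $P$ in $N$ variables, say that a closed surface *satisfies* $P$ if $P(\lambda_{j_1},\dots,\lambda_{j_N})=0$ for some distinct indices $j_i\geq1$.

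**Lemma 4.** *Consider the property of satisfying $P$, or the property of having a cusp form. If it holds for uncountably many members of an analytic family over an interval, then it holds for all members and is realised by fixed branches. Consequently:*

1. *if one surface in $\mathcal T_g$ does not satisfy $P$, then a generic surface does not;*
2. *if one four-punctured sphere has no cusp forms, then such spheres are dense in their Teichmüller space.*

*Proof.* There are countably many finite tuples of branches, so one tuple realises the property uncountably often. For a fixed tuple the property is an analytic condition. In the case of cusp forms, it says that the eigenvalues coincide and that the matrix of zero modes has a kernel. It therefore holds identically.

By Lemma 3 and connectedness, a straight line through a surface without the property contains only countably many surfaces with it. This proves (2). In (1), the exceptional set is a countable union of closed sets. These are null by integration in polar coordinates, and hence nowhere dense. ∎

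The next lemma is a version of results in [Wo1, Ju]. We include a proof because our necks are pinched at different rates.

**Lemma 5.** *Fix $\tau$ and distinct numbers $c_\gamma>0$, and put $\ell_\gamma=e^{-c_\gamma L}$. Every branch $\lambda(L)$ has a finite limit as $L\to\infty$.*

*Proof.* The coordinate $x=\ell\cot(\ell y)$ is analytic in $\varepsilon$. In it, the neck has metric $dx^2/V+V\,d\theta^2$, with $V=x^2+\varepsilon$. We realise the family on a fixed surface, with this metric on the collars $|x|\le\frac14$. Elsewhere the metric is analytic up to $\varepsilon=0$.

Let $u$ be the real normalised eigenfunction. On the collar $\gamma$, let $v$ be $u$ minus its zero mode, and put $m_\gamma=\int v^2$ and $I_\gamma=\int v^2/V$. Then
$$\textstyle\sum m_\gamma\le1,\qquad \varepsilon_\gamma I_\gamma\le m_\gamma,\qquad I_\gamma\le\lambda.$$
The first variation formula gives $\lambda'\le\sum2c_\gamma\varepsilon_\gamma(\int_\gamma V^{-2}u_\theta^2+C\lambda)$. Let $\chi$ be $V^{-1/2}$ times a fixed cutoff equal to $1$ near $x=0$. Then $|\nabla\chi|^2\le C/V$, so
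$$\int|\nabla(\chi v)|^2=\int(\lambda\chi^2+|\nabla\chi|^2)v^2\le(\lambda+C)I_\gamma.$$
The left side bounds $\int_\gamma V^{-2}u_\theta^2-C\lambda$. Hence
$$(\log(\lambda+C))'\le\sum_\gamma2c_\gamma\varepsilon_\gamma(I_\gamma+C).\tag2$$

*Claim: if $\lambda\varepsilon_\gamma$ is bounded, then $\varepsilon_\gamma I_\gamma\le(1-\vartheta)m_\gamma$ for large $L$.*

Assume the claim. Order the rates as $c_1<\dots<c_n$, and put $c_0=0$. By (2), $\lambda=O(e^{2c_nL})$.

Suppose that $\lambda=O(e^{2c_aL})$ with $a\geq1$. The terms of (2) with index above $a$ are then integrable, since $I_\gamma\le\lambda$. Applying the claim to the neck $a$ gives $\lambda=O(e^{2c'L})$ for some $c'<c_a$. So the term with index $a$ is integrable too, and the right side of (2) is at most $2c_{a-1}$ plus an integrable function. By descending induction, $(\log(\lambda+C))'$ has an integrable upper bound. Since $\lambda\geq0$, it converges.

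To prove the claim, put $x=\ell\sinh\rho$, so that $|\rho|\le R=\log(1/\ell)+O(1)$ and $\varepsilon/V=\operatorname{sech}^2\rho$. For $k\neq0$, the function $f=(\cosh\rho)^{1/2}u_k$ satisfies
$$f''+Qf=0,\qquad Q=r^2-(\nu^2+\tfrac14)\operatorname{sech}^2\rho,$$
where $r^2=\lambda-\frac14$ and $\nu=2\pi|k|/\ell$. It suffices to show that $\int_0^1f^2\le C\int_1^Rf^2$ for real solutions that are even or odd. If $\nu^2\ge r^2\cosh^22$, this holds because $f^2$ is even and convex on $[-2,2]$.

Otherwise $\nu\asymp r\asymp1/\ell$. As $\rho\to\infty$ we have $f=A\cos(r\rho+\delta)+o(1)$. The hypergeometric connection formula gives
$$\delta=\delta_0(r)-\arg\Gamma\big(a+\tfrac i2(r+\nu)\big)-\arg\Gamma\big(a+\tfrac i2(r-\nu)\big),$$
with $a=\frac14$ or $\frac34$ according to parity. Thus $\partial_\nu\delta=O(\log r)$. Integrating the derivative of the Wronskian of $f$ and $\partial_\nu f$ gives
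$$2\nu\int_0^\infty f^2\operatorname{sech}^2\rho=-A^2r\,\partial_\nu\delta.$$
Hence $\int_0^1f^2\le CA^2R$.

For $\rho\ge3$, the function $Q$ is increasing and at least $r^2/2$. So $f^2+f'^2/Q$ decreases to $A^2$, and $f'^2+Qf^2$ increases to $r^2A^2$. Integration by parts gives $\int_3^Rf'^2=\int_3^RQf^2+O(rA^2)$. Therefore $A^2(R-3)\le3\int_3^Rf^2+O(A^2/r)$, which proves the claim. ∎

### 2.3. Necks as boundary conditions

Let $\lambda$ range over a small closed disc $D$ about a number $\lambda_\circ>0$, so that $0<\operatorname{Re}s<1$. We truncate all cusps of $X_0$ at a large fixed height $Y$, and replace what was removed by boundary conditions. Consider one neck, and label its cusps $i=1,2$, with $i'=3-i$. The modes satisfy
$$-f''+(2\pi k)^2f=\lambda V_\varepsilon f.\tag3$$
We identify a solution of (3) with its Cauchy data at $Y$.

**The zero mode.** For $k=0$, the Frobenius expansion at $y=0$ assigns to $f$ a *leading part*: the solution of the equation with $\varepsilon=0$ that differs from $f$ by $O(y^2)$. This isomorphism is holomorphic in $(\lambda,\varepsilon)$. We write the leading part as $\sqrt y\,\varphi(\log y)$, or as $\alpha y^s+\beta y^{1-s}$ if $s\ne\frac12$.

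The gluing says that $u_0^1\pm u_0^2$ is a multiple of $F_\pm(\ell y)$. Here $F_\pm$ are the solutions of $-F''=\lambda F/\sin^2x$ that are even and odd about $\pi/2$:
$$F_+=\sin^s\!x\;{}_2F_1(\tfrac s2,\tfrac s2;\tfrac12;\cos^2x),\qquad F_-=\sin^s\!x\cos x\;{}_2F_1(\tfrac{s+1}2,\tfrac{s+1}2;\tfrac32;\cos^2x).$$
Up to constants, their leading parts are
$$\frac{\Gamma(\frac12-s)}{\Gamma(\frac{1-s+a}2)^2}\,x^s+\frac{\Gamma(s-\frac12)}{\Gamma(\frac{s+a}2)^2}\,x^{1-s},\qquad a=0,1.$$
For $s\neq\frac12$, the gluing condition on the vectors $\alpha,\beta\in\mathbb C^2$ is therefore
$$\alpha=\ell^{2s-1}M(s)\beta,\tag4$$
with $M$ holomorphic and invertible. At $s=\frac12$ both leading parts contain a logarithm. So near $\lambda=\frac14$ the condition is
$$\varphi(\log\tfrac1\ell)=-B(\lambda)\varphi'(\log\tfrac1\ell),\tag5$$
where $B$ is holomorphic, real for real $\lambda$, and has eigenvectors $(1,\pm1)$. Its two eigenvalues differ because $F_+$ and $F_-$ are independent. Thus *the off-diagonal entry of $B(\frac14)$ is non-zero.*

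**The other modes.** We allow $\varepsilon=\pi^2/T^2$ to be complex, with $T$ in
$$\Sigma=\{|T|>T_1,\ -\tfrac\pi4<\arg T<\tfrac{5\pi}4\},\qquad T_1\geq100Y.$$
For $k\ge1$, let $J_k=J_k(\cdot\,;T)$ be the solution of (3) asymptotic to $e^{-2\pi ky}$ along the ray from $Y$ at angle $\frac12\arg T-\frac\pi4$. For $T=\infty$, we take the decaying solution in the cusp with the same normalisation.

Since $V_\varepsilon$ is even, the operator $(\Pi f)(y)=f(e^{-i\pi}y)$ acts on the solutions of (3). The exponents at $0$ are $s$ and $1-s$, so
$$\Pi^2+2i\sin(\pi s)\,\Pi=1.\tag6$$

**Lemma 6.** *The function $J_k$ is holomorphic in $(\lambda,T)$. At $y=Y$ and $y=e^{-i\pi}Y$, the function $m=e^{2\pi ky}J_k$ satisfies*
$$k|m-1|+|m'|\le C/Y,\qquad k|m-m_\infty|+|m'-m'_\infty|\le C/|T|,$$
*where $m_\infty$ is its value at $T=\infty$. For real $T>T_1$ and $q=e^{-2\pi kT}$,*
$$J_k(T-y)=q\,\Pi J_k(y),\qquad J_k(\cdot\,;e^{i\pi}T)\in\mathbb C^*\,(1-q^2\Pi^2)J_k(\cdot\,;T).\tag7$$

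*Proof.* Consider the path formed by the lower semicircle from $-Y$ to $Y$, followed by the ray. Along it, $\operatorname{Re}y$ increases. The ray makes an angle of at least $\pi/8$ with $\mathbb RT$, so $|V_\varepsilon|\le C|y|^{-2}$ on the path. Also $V_\varepsilon-y^{-2}=O(|T|^{-2})$ for $|y|\le|T|/2$. Hence
$$\int|V_\varepsilon|\le C/Y,\qquad \int|V_\varepsilon-y^{-2}|\le C/|T|.$$
The estimates follow by iterating
$$m(y)=1-\lambda\int_y^\infty\frac{1-e^{-4\pi k(z-y)}}{4\pi k}\,V_\varepsilon(z)m(z)\,dz.$$
By Cauchy's theorem the ray may be turned slightly, which gives holomorphy in $T$.

Let $T$ be real, write $J=J_k$, and put $Sf(y)=f(T-y)$. Periodicity of $V_\varepsilon$ gives $J(y+T)=qJ(y)$ in the lower half-plane. So $SJ=q\Pi J$, and hence $S\Pi J=q^{-1}J$.

The solution $\tilde J=J_k(\cdot\,;e^{i\pi}T)$ has the same periodicity in the upper half-plane, so $S\tilde J=q\Pi^{-1}\tilde J$. This equation determines $\tilde J$ up to a scalar, since $\det(\Pi S)=1$ and $0<q<1$. By (6), it is also satisfied by
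$$(1-q^2\Pi^2)J=(1-q^2)J+2iq^2\sin(\pi s)\,\Pi J.\qquad∎$$

For large $Y$, the functions $J_k$ and $\Pi J_k$ form a basis of solutions, in which the matrix of $\Pi$ depends only on $\lambda$. Fix $\varrho\geq\max(e^{4\pi Y},2\sup_D\|\Pi^2\|)$. We introduce two further small parameters:

- a pair $w=(w_+,w_-)$, with $w_{\pm k}:=w_\pm^k$ for $k\geq1$;
- a sequence $t=(t_j)_{j\ge1}$, with norm $\|t\|=\sup\varrho^j|t_j|$.

Put $H_k=\exp(-\sum_{n\ge1}t_{nk}\Pi^{2n}/n)$. For $k\ne0$ we impose
$$H_{|k|}u_k^i=a_k^iJ_{|k|}+b_k^i\,\Pi J_{|k|},\qquad b^i_{-k}=w_k\,a_k^{i'}.\tag8$$
The geometric gluing is $u^1_{-k}(y)=e^{2\pi ik\tau}u^2_k(T-y)$. By (7), it is the special case
$$T>0,\qquad t=0,\qquad w_\pm=e^{-2\pi T\pm2\pi i\tau}.\tag9$$

Let $u_\perp$ denote $u$ without its zero modes. Condition (8) has the form $(\partial_y+\mathcal N)u_\perp=0$ at $y=Y$. On the four modes $u^i_{\pm k}$, the operator $\mathcal N$ equals $\psi_k(W_k)$, where
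$$(W_ka)^i_{-j}=w_ja_j^{i'}\quad(j=\pm k),\qquad \psi_k(z)=-\frac{f_z'(Y)}{f_z(Y)},\qquad f_z=H_k^{-1}(J_k+z\Pi J_k).$$
Let $\mathcal N_0(\lambda)$ be its value at $(T,w,t)=(\infty,0,0)$. This expresses decay in a cusp, and we use it in the free cusps. Lemma 6 and the bound $\|H_k-1\|\le C\|t\|\varrho^{-k}$ show that $\mathcal N:H^{3/2}\to H^{1/2}$ is holomorphic in all parameters, with
$$\|\mathcal N-\mathcal N_0(\lambda)\|=O(|T|^{-1}+|w|+\|t\|).$$

**Reduction to finite dimensions.** On the truncated surface, consider
$$\mathcal A:H^2\to L^2\oplus H^{1/2}_\perp,\qquad u\mapsto\big((\Delta_\varepsilon-\lambda)u,\ (\partial_y+\mathcal N)u_\perp\big).$$
We have $\mathcal N_0=|D_\theta|$ modulo a bounded operator, and the elliptic boundary problem $\partial_y+|D_\theta|$ has index zero. As $\mathcal A$ imposes nothing on the zero modes, it is Fredholm with index equal to the number of cusps of $X_0$. For $\varepsilon=0$ and $\mathcal N=\mathcal N_0(\lambda)$, its kernel is the space of solutions on $X_0$.

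Near $(\lambda_\circ,0,\mathcal N_0(\lambda_\circ))$, Lyapunov–Schmidt reduction identifies $\ker\mathcal A$ with the kernel of a finite matrix that is holomorphic in $(\lambda,\varepsilon,\mathcal N)$. In particular, normalised kernel elements have convergent subsequences as the parameters converge.

## 3. Main proof

Part (1) of the Main Theorem is proved in three steps:

1. four-punctured spheres without cusp forms are dense;
2. the eigenvalues of a model built from such spheres are algebraically independent;
3. the true eigenvalues are close enough to those of the model to inherit this property.

### 3.1. Pieces without cusp forms

**Theorem 7.** *The four-punctured spheres without cusp forms are dense in their Teichmüller space.*

By Lemma 4, we may assume for contradiction that every four-punctured sphere has a cusp form. Let $X_0$ consist of two thrice-punctured spheres joined by one neck. By Lemmas 4 and 5, for each $\tau$ there is a branch of cusp eigenvalues of $X(\ell,\tau)$ with a finite limit $\lambda(\tau)$ as $\ell\to0$.

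By (F1), $\lambda(\tau)\ge\frac14$. Equality would give a non-zero solution on $X_0$ at $\frac14$ whose zero modes vanish in the free cusps. This contradicts (1), since $\Phi'_{pq}(\frac12)\ne0$ for $p\ne q$. We can therefore choose $\lambda_\circ>\frac14$ such that each of its neighbourhoods contains $\lambda(\tau)$ for uncountably many $\tau$. On $D$, choose $s$ with $\operatorname{Im}s>0$.

For $\zeta\in\mathbb P^1$, call $(\lambda,T,w,t)$ *$\zeta$-cuspidal* if $\ker\mathcal A$ contains some $u\ne0$ whose zero modes vanish in the free cusps and satisfy $\alpha=\zeta M(s)\beta$ in the neck. For $\zeta=\infty$ this last condition means $\beta=0$. Being $\zeta$-cuspidal amounts to the vanishing of finitely many minors. These are polynomials in $\zeta$ with bounded holomorphic coefficients.

For generic $\lambda$, no non-zero solution on $X_0$ has vanishing zero modes in the free cusps, because $\Phi_{pq}\not\equiv0$. So one minor $f_0$ is independent of $\zeta$ and is not identically zero at $(T,w,t)=(\infty,0,0)$. Shrink $D$ so that, at these parameters, $f_0$ has no zeros in $D\setminus\{\lambda_\circ\}$. Then enlarge $T_1$ and restrict to $|w_\pm|,\|t\|<\delta<1$, so that $f_0\neq0$ on $\partial D$.

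Define the following sets of parameters $(T,w,t)$:

- $Z_m$, for $m\geq0$: some $\lambda\in D$ is $\zeta$-cuspidal with $\zeta=(\pi e^{i\pi m}/T)^{2s-1}$;
- $Z_*$: some $\lambda\in D$ is $\zeta$-cuspidal for every $\zeta$.

Functions $f_0,\dots,f_n$ have a common zero in $D$ exactly when the polynomial
$$z\mapsto\prod_{f_0(\lambda)=0}\ \sum_iz^if_i(\lambda)$$
vanishes identically. Its coefficients are holomorphic in the parameters. Hence each of the sets above is cut out by holomorphic functions of polynomial growth in $T$.

**Lemma 8.** *Let $(Z,Z')$ be $(Z_m,Z_{m+1})$ or $(Z_*,Z_*)$.*

1. *If $(T_0+ij,w,t)\in Z$ for all large integers $j$, then $\Sigma\times\{(w,t)\}\subset Z$.*
2. *If $\Sigma\times\{(w,t)\}\subset Z$ and $\|t\|+\varrho|\sigma|<\delta$, then $\Sigma\times\{(w,t+(\sigma^j)_j)\}\subset Z'$.*

*Proof.* (1) After division by a power of $T$, the defining functions are bounded on the half-plane $\operatorname{Im}T>T_1$. The zeros $T_0+ij$ violate the Blaschke condition, so the functions vanish identically.

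(2) Adding $(\sigma^j)_j$ to $t$ multiplies $H_k$ by $1-\sigma^k\Pi^2$. Replacing $(T,m)$ by $(e^{i\pi}T,m+1)$ changes neither $\varepsilon$ nor $\zeta$. By (7), for large real $T$ the parameters
$$(T,w,t)\qquad\text{and}\qquad\big(e^{i\pi}T,\ w,\ t+(e^{-4\pi jT})_j\big)$$
therefore define the same problem. So the second triple lies in $Z'$. By the identity theorem, it does so on the connected set
$$\{|T|>T_1,\ \arg T<\tfrac\pi4,\ \|t\|+\varrho e^{-4\pi\operatorname{Re}T}<\delta\}.$$
For $\sigma\ne0$, take $T=T_0-ij$ with $e^{-4\pi T_0}=\sigma$, and apply (1) to $Z'$. The case $\sigma=0$ follows because $Z'$ is closed. ∎

**Lemma 9.** *For every $N$, all small $w$, and all small $t$ supported in $\{1,\dots,N\}$, there is $\lambda\in D$ such that $(\lambda,\infty,w,t)$ is $\zeta$-cuspidal for every $\zeta$.*

*Proof.* For uncountably many $\tau$, the parameters (9) lie in $Z_0$ for all large $T$. By the identity theorem, they lie in $Z_0$ for all complex $(T,\tau)$ with $T\in\Sigma$ and $|w_\pm|<\delta$. Replacing $T$ by $T+ij$ does not change $w$. So Lemma 8(1) and closedness give $(T,w,0)\in Z_0$ for all $T$ and $w$.

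Lemma 8(2) with $\sigma=0$ gives the same conclusion for every $Z_m$. Now $f_0$ has finitely many zeros in $D$, and $|e^{i\pi(2s-1)}|\ne1$. So one $\lambda$ is $\zeta$-cuspidal for infinitely many $\zeta$, and hence for all $\zeta$. Thus $(T,w,0)\in Z_*$.

Next, apply Lemma 8(2) repeatedly, letting $\sigma$ run $m$ times through the $n$-th roots of $t_n/(mn)$. As $m\to\infty$, the total increment converges in norm to the sequence with the single entry $t_n$ in place $n$. The partial increments have norm at most $\varrho^n|t_n|+o(1)$. Doing this for $n=1,\dots,N$ and using closedness gives $(T,w,t)\in Z_*$. Finally, let $T\to\infty$. ∎

The cusp form therefore survives independent changes of the boundary condition in each of the first $N$ modes. We show that this is impossible.

*Proof of Theorem 7.* From now on $T=\infty$. By unique continuation and finite-dimensionality, we can choose $N$ such that no cusp form of $X_0$ at $\lambda_\circ$ has all modes $|k|\le N$ zero in the neck.

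*Step 1: real parameters.* Put $\tilde\Pi=\Pi+i\sin\pi s$. For real $\lambda$ we have $\overline{\Pi J_k}=\Pi^{-1}J_k$, so $\tilde\Pi J_k$ is real by (6). Up to a scalar, $H_k^{-1}=1+\rho_k\tilde\Pi$, where
$$\rho_k=-2i\sin(\pi s)\,t_k+(\text{linear terms in }t_{2k},t_{3k},\dots)+O(|t|^2).$$
Thus $\omega=(\lambda,\rho_1,\dots,\rho_N,w)$ is a system of coordinates near $\omega_\circ=(\lambda_\circ,0,0)$. Since $J_k$ and $\Pi J_k$ are independent, both $\psi_k'(0)$ and $\partial_{\rho_k}\psi_k(0)$ are non-zero.

Consider the analytic set of points that are $\zeta$-cuspidal for all $\zeta$. It meets the $\lambda$-axis only at $\omega_\circ$, and by Lemma 9 it has codimension one there. So it contains a hypersurface $\mathcal H$ through $\omega_\circ$, defined by a Weierstrass polynomial in $\lambda$ over $(\rho,w)$.

Let $\mathcal W(\omega)\subset\ker\mathcal A$ be the subspace with $\alpha=0$ in the neck. We include this condition in $\mathcal N$, letting it act on those two zero modes by $(s-1)/Y$. Let $\mathcal K(\omega)\subset\mathcal W(\omega)$ be the subspace with vanishing zero modes in the free cusps. Then $\mathcal K\ne0$ on $\mathcal H$.

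Write $\langle\cdot,\cdot\rangle$ for the bilinear pairing on the boundary circles. If $u\in\mathcal K(\omega)$, $v\in\mathcal W(\omega')$ and $w'=0$, then Green's formula gives
$$(\lambda-\lambda')\int uv=\big\langle(\mathcal N(\omega)-\mathcal N(\omega'))u,v\big\rangle.\tag{10}$$
On the non-zero modes, $\partial_\lambda\mathcal N(\omega_\circ)$ is the negative multiplier $-J_k(Y)^{-2}\int_Y^\infty J_k^2\,y^{-2}dy$.

Take $\omega\in\mathcal H$ near $\omega_\circ$ with $\rho$ real and $w=0$, and let $0\ne u\in\mathcal K(\omega)$. Green's formula for $u$ and $\bar u$ then reads
$$\operatorname{Im}\lambda\cdot(\text{a positive number})=\frac{\operatorname{Im}s}Y\sum_i|u_0^i(Y)|^2.$$
So $\operatorname{Im}\lambda\geq0$. Using $\zeta=\infty$ in place of $\zeta=0$ gives the opposite inequality. Hence $\lambda$ is real, all zero modes of $u$ vanish, and $\mathcal K(\omega)$ is closed under conjugation. Moreover, the form
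$$\mathcal P(u,v)=\int uv-\langle\partial_\lambda\mathcal N\,u,v\rangle$$
satisfies $\mathcal P(u,\bar u)>0$ for $0\neq u\in\mathcal K(\omega)$.

*Step 2: varying $\rho$.* For $w=0$ the problem splits over the two spheres, with $\mathcal W=\mathcal W_1\oplus\mathcal W_2$ and $\mathcal K=\mathcal K_1\oplus\mathcal K_2$. The problem defining $\mathcal W_i$ has index $2$, and by Green's formula $\mathcal K_i$ annihilates its range. Hence
$$\dim\mathcal W_i\ge\dim\mathcal K_i+2.\tag{11}$$

For $k\le N$, let $\mathcal S_{k,i}$ be the analytic set of $(\lambda,\rho)$ at which two independent elements of $\mathcal W_i$ have vanishing modes $\pm k$ in the neck. It is invariant under changes of $\rho_k$. It is also proper: for $\rho=0$ and generic $\lambda$, the space $\mathcal W_i$ is spanned by the two Eisenstein series of the free cusps, whose modes are non-zero by (F2).

On some small ball with real centre near $0$, the set $\mathcal H\cap\{w=0\}$ contains a holomorphic graph $\lambda=\lambda(\rho)$. If $\partial_k\lambda\not\equiv0$, this graph is not contained in $\mathcal S_{k,i}$, since otherwise $\mathcal S_{k,i}$ would have interior points. We can therefore choose a real point $\omega_*=(\lambda_*,\rho_*,0)$ on the graph that avoids all such $\mathcal S_{k,i}$, and near which $\dim\mathcal K$ is constant along the graph.

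Differentiate (10) along a holomorphic section of $\mathcal K$. At $\omega_*$ we obtain
$$\partial_k\lambda\cdot\mathcal P(u,v)=\partial_{\rho_k}\psi_k(0)\sum_i\big(u^i_kv^i_{-k}+u^i_{-k}v^i_k\big)\qquad(u\in\mathcal K,\ v\in\mathcal W),\tag{12}$$
where the modes are evaluated at $Y$. Taking $v=\bar u$ shows that evaluation of the modes $\pm k$ is zero on $\mathcal K$ if $\partial_k\lambda=0$, and injective otherwise. By the choice of $N$, the second case occurs for some $k\le N$. Fix the least such $k$.

By (11), the $\mathcal P$-orthogonal complement of $\mathcal K$ in $\mathcal W_i$ has dimension at least $2$. Since $\omega_*\notin\mathcal S_{k,i}$, it contains an element $v^i$ with $(v^i_k,v^i_{-k})\ne0$. Equation (12) then gives $\dim\mathcal K_i\le1$. If $\mathcal K_i\neq0$, it is spanned by a real function whose modes $k$ and $-k$ are both non-zero. We can therefore choose a real $\tau$ such that, for $i=1,2$,
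$$e^{2\pi ik\tau}u_k^{i'}v^i_k+e^{-2\pi ik\tau}u^{i'}_{-k}v^i_{-k}\ne0\qquad\text{whenever }0\ne u\in\mathcal K_{i'}.\tag{13}$$

*Step 3: varying $w$.* Put $w_\pm=\eta e^{\pm2\pi i\tau}$ and let $\eta\downarrow0$. There are points $\omega_\eta=(\lambda_\eta,\rho_*,w)\in\mathcal H$ with $\lambda_\eta\to\lambda_*$. Choose normalised $u_\eta\in\mathcal K(\omega_\eta)$, and let $d$ be the $H^2$-distance from $u_\eta$ to $\mathcal K(\omega_*)$.

The operator $\mathcal N(\omega_\eta)-\mathcal N(\lambda_\eta,\rho_*,0)$ has norm $O(\eta)$. The modes below $k$ vanish on $\mathcal K(\omega_*)$, so on this space it equals $\psi_k'(0)W_k+o(\eta^k)$. The closed range estimate at $\omega_*$ gives
$$d\lesssim|\lambda_\eta-\lambda_*|+\eta d+\eta^k.$$
Formula (10), with $v$ the conjugate of the nearest element of $\mathcal K(\omega_*)$, gives
$$|\lambda_\eta-\lambda_*|\lesssim\eta d+\eta^k.$$
So both quantities are $O(\eta^k)$. Along a subsequence, $u_\eta\to u\in\mathcal K(\omega_*)$ with $u\neq0$.

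Now take $v=v^i$ in (10), divide by $\eta^k$ and pass to the limit. Since $\mathcal P(u,v^i)=0$, the expression in (13) vanishes. Hence both components of $u$ are zero, a contradiction. ∎

### 3.2. Algebraic independence of model eigenvalues

Fix $g\geq2$. Given a four-punctured sphere near the surface of $\Gamma_0(6)$, let $X_0$ consist of $g-1$ copies of it, indexed cyclically. Pair the cusps $1$ and $2$ of each copy with the cusps $6$ and $3$, respectively, of the next copy. Then $X(\ell,0)$ is closed of genus $g$. For a matrix $G$ indexed by the cusps, write $G_{\gamma\gamma'}$ for its $2\times2$ blocks. We now regard $B$ as block diagonal.

**Lemma 10.** *The sphere can be chosen so that the following hold.*

1. *$X_0$ has no cusp forms and no eigenvalues in $(0,\frac14)$.*
2. *For $\lambda$ near $\frac14$, the operator $\mathcal A$ of $X_0$ is surjective. The zero modes of solutions are exactly those with $\varphi(0)=A(\lambda)\varphi'(0)$, where $A$ is a holomorphic matrix.*
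3. *The matrix $G=A(\frac14)+B(\frac14)$ is real and symmetric. For each neck $\gamma$, the block $G_{\gamma\gamma}$ has distinct eigenvalues $\kappa_{\gamma,\pm}$, and $G_{\gamma'\gamma}$ is invertible for some $\gamma'\ne\gamma$.*

*Proof.* For $\Gamma_0(6)$ itself, (F1) and formula (1) give statement (2), with $A(\frac14)=\frac12\Phi'(\frac12)$. Surjectivity holds because the dimension of the kernel equals the index. By (F2), at $\lambda=\frac14$,
$$A_{16}=A_{23}=0,\qquad A_{12}=A_{63}=-a_2,\qquad A_{13}=A_{62}=-a_3,$$
where $a_l=\sqrt l\log l/(l-1)$. Thus $a_2=0.98\ldots$ and $a_3=0.95\ldots$.

The off-diagonal entry of $G_{\gamma\gamma}$ is that of $B(\frac14)$, so it is non-zero. Let $\gamma'$ be the other neck from the same copy to the next. Then $G_{\gamma'\gamma}=-a_2I$ for $g\ge3$, and $G_{\gamma'\gamma}=-\left(\begin{smallmatrix}a_2&a_3\\a_3&a_2\end{smallmatrix}\right)$ for $g=2$. Both are invertible.

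Statements (2) and (3) persist for nearby spheres, with symmetry following from Green's formula. An $L^2$ eigenfunction with $\lambda=\frac14-b^2$ has $\varphi'(0)=-b\varphi(0)$, which (2) excludes uniformly for small $b$. The rest of $(0,\frac14)$ is excluded for nearby spheres by (F1), (F2) and min–max. Now apply Theorem 7. ∎

Put $\ell_\gamma=e^{-c_\gamma L}$, $h=1/L$ and $\lambda=\frac14+h^2x^2$. Then $-\varphi''=h^2x^2\varphi$. Regard $c=(c_\gamma)$ as a diagonal matrix indexed by the cusps. The condition $\varphi(0)=A\varphi'(0)$ and condition (5) together say that $\varphi'(0)$ lies in the kernel of
$$\mathbf S(x,h,c)=\frac{\sin(cx)}x+h\cos(cx)(A+B)-h^2x\,B\sin(cx)A.\tag{14}$$
Here $A$ and $B$ are evaluated at $\lambda$. This matrix is holomorphic in $(x,h,c)$ for small $|hx|$.

A *label* is a triple $\iota=(\gamma,j,\pm)$ with $j\ge1$. Let $\Omega_\iota\subset(\mathbb C^*)^{2g-2}$ be the set where $jc_{\gamma'}/c_\gamma\notin\mathbb Z$ for all $\gamma'\ne\gamma$. For $c\in\Omega_\iota$, substitute
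$$x=\frac{\pi j}{c_\gamma}\Big(1-\frac{h\xi}{c_\gamma}\Big)\tag{15}$$
and divide the two rows of $\mathbf S$ belonging to $\gamma$ by $h$. At $h=0$, the determinant becomes a non-zero multiple of $\det(G_{\gamma\gamma}-\xi)$.

The implicit function theorem gives a root $x_\iota(h,c)$ of $\det\mathbf S$, holomorphic near $\{0\}\times\Omega_\iota$, with $\xi=\kappa_{\gamma,\pm}$ at $h=0$. We define the *model eigenvalues*
$$\Lambda_\iota=\tfrac14+h^2x_\iota(h,c)^2.$$
They are pairwise distinct power series in $h$, with coefficients holomorphic in $c$. Finite intersections of the sets $\Omega_\iota$ are connected, so these series lie in a common integral domain.

**Theorem 11.** *The series $\Lambda_\iota$ are algebraically independent over $\mathbb C$.*

*Proof.* Otherwise, take a minimal dependent set $I$ of labels and a non-trivial relation $P=0$ among them. Choose $\iota\in I$ with $j$ maximal, say $\iota=(\gamma,j,+)$. Substitute the other members of $I$ into $P$. By minimality, this gives a non-zero polynomial $\hat P$ in one variable, with $\hat P(\Lambda_\iota)=0$.

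Take $\gamma'$ as in Lemma 10(3). We show that, for every large $k$ coprime to $j$, one of $\Lambda_{\gamma',k,\pm}$ is a root of $\hat P$. This gives infinitely many roots, a contradiction.

Put $n=k/j$ and $c_{\gamma'}=nc_\gamma+\delta$. Let the remaining coordinates of $c$ vary near a generic point. For $i<j$ we have $ik/j\notin\mathbb Z$. For $i\le j$ and $k>j^2$ we have $ij/k\notin\mathbb Z$. So all series with labels in $I$, other than $(\gamma,j,\pm)$, are holomorphic near $h=\delta=0$.

*Approaching the crossing.* Put $h=\delta\eta$ and use (15). Divide the rows of $\gamma$ by $h$ and those of $\gamma'$ by $\delta$. The resulting matrix is holomorphic in $(\delta,\eta)$. At $\delta=\eta=0$, its determinant is again a non-zero multiple of $\det(G_{\gamma\gamma}-\xi)$. Hence $x_{\gamma,j,\pm}$ extend holomorphically to a neighbourhood of $\delta=\eta=0$, and the relation holds there. Exchanging the roles of the two necks shows that $x_{\gamma',k,\pm}$ extend as well.

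*Inside the crossing.* Put $\delta=nzh$, so that $z=1/(n\eta)$. Use (15) and divide the rows of both necks by $h$. At $h=0$, the roots $\xi$ are the eigenvalues of
$$\mathbf H(z)=\begin{pmatrix}G_{\gamma\gamma}&n^{-1/2}G_{\gamma\gamma'}\\ n^{-1/2}G_{\gamma'\gamma}&z+n^{-1}G_{\gamma'\gamma'}\end{pmatrix}.$$
For large $z$ they are distinct. The two bounded ones, $\xi_\pm$, correspond to $x_{\gamma,j,\pm}$. The other two correspond to $x_{\gamma',k,\pm}$.

Fix disjoint closed discs $D_\pm$ centred at $\kappa_{\gamma,\pm}$. Since $\mathbf H=\operatorname{diag}(G_{\gamma\gamma},z)+O(n^{-1/2})$, for large $n$ the eigenvalue $\xi_\pm$ is simple, holomorphic and bounded outside $D_\pm$.

If $v$ is a unit eigenvector of $G_{\gamma\gamma}$ for $\kappa_{\gamma,+}$, then
$$\xi_+(z)=\kappa_{\gamma,+}-\frac{|G_{\gamma'\gamma}v|^2}{nz}+O(z^{-2}).$$
So $\xi_+$ is not constant. It is a root of a monic polynomial over $\mathbb C[z]$. If it continued to a single-valued function through $D_+$, it would be entire and bounded, contradicting Liouville's theorem.

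There is therefore a loop based at large $z$, avoiding $D_-$ and the finitely many points where $\mathbf H$ has a multiple eigenvalue, that moves $\xi_+$. This loop fixes $\xi_-$. So it carries $\xi_+$ to one of the two unbounded eigenvalues.

By the implicit function theorem, the four roots of $\det\mathbf S$ continue along this loop for small $h$, holomorphically in all parameters. The relation continues with them. On return, $x_\iota$ has become one of $x_{\gamma',k,\pm}$, and every other member of $I$ is unchanged. The new relation holds near $\delta=\eta=0$, and hence, by the identity theorem, as an identity of power series. ∎

### 3.3. Algebraic independence of spectrum over the rationals

**Lemma 12.** *Suppose that the numbers $c_\gamma>0$ are linearly independent over $\mathbb Q$. Along $X(\ell,0)$ with $\ell_\gamma=e^{-c_\gamma L}$, each non-zero branch satisfies one of the following as $L\to\infty$:*

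1. *$\lambda(L)\asymp e^{-c_\gamma L}$ for some neck $\gamma$;*
2. *$\lambda(L)=\Lambda_\iota(1/L,c)+O(e^{-\vartheta L})$ for some label $\iota$.*

*Different members of the analytic eigenbasis have different necks in (1) and different labels in (2).*

*Proof.* Let $\lambda_\circ$ be the limit given by Lemma 5.

*Case $\lambda_\circ=0$.* Simple closed geodesics other than the necks have lengths bounded below. Cut the necks in order of increasing length, and let $\gamma_i$ be the one at which the number of components reaches $i+1$. By (F3), $\lambda_i\asymp\ell_{\gamma_i}$ for $1\le i\le g-2$, while $\lambda_{g-1}$ is bounded below. The $\gamma_i$ are distinct, so these eigenvalues are eventually simple. This gives (1).

*Case $0<\lambda_\circ<\frac14$.* Take $s>\frac12$. Along a subsequence, the eigenfunctions, normalised on the truncated surface, converge to a non-zero solution on $X_0$. By (4) it has $\alpha=0$, so it lies in $L^2$. This contradicts Lemma 10(1).

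*Case $\lambda_\circ>\frac14$.* Write $s=\frac12+ix/L$. Then $x$ tends continuously to infinity, and (4) reads $\alpha=e^{-2icx}M\beta$. Evaluate $M$ and $\Phi$ at the limit of $s$. The trigonometric polynomial $x\mapsto\det(1-e^{-2icx}M\Phi)$ has mean value $1$. We can therefore let $L\to\infty$ along a sequence on which its modulus is at least $\frac12$. A limit solution has $\beta=\Phi\alpha$, and hence $\alpha=\beta=0$. It is a cusp form, which again contradicts Lemma 10(1).

*Case $\lambda_\circ=\frac14$.* Since $\mathcal A$ is surjective, its kernel depends holomorphically on $(\lambda,\varepsilon,\mathcal N)$. The eigenspace is therefore isomorphic to the kernel of (14) with $A$ replaced by a holomorphic matrix $A+O(e^{-\vartheta L})$. The error is uniform on a disc about $\frac14$. Call the modified matrix $\tilde{\mathbf S}$.

Along the branch, $x$ is non-negative or imaginary, and $hx\to0$. For imaginary $x$ with $|x|\geq1$, the matrix
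$$x\cos(cx)^{-1}\tilde{\mathbf S}=\tan(cx)+O(|hx|)$$
is invertible, so such values do not occur. For real $x$ we have $x\tilde{\mathbf S}=\sin(cx)+O(hx)$, so $\prod_\gamma\sin(c_\gamma x)\to0$. This product is a non-zero trigonometric polynomial, and $x$ is continuous in $L$. Hence $x$ is bounded. It follows that $x$ converges to a zero $\pi j/c_\gamma$ of $\det(\sin(cx)/x)$.

Near this point, $\det\mathbf S$ is a unit times $(x-x_{\gamma,j,+})(x-x_{\gamma,j,-})$, and the two roots are at distance $\asymp h$. By Rouché's theorem, $\det\tilde{\mathbf S}$ has exactly two zeros there. They are simple, and one is exponentially close to each root. Their kernels are thus one-dimensional. Continuity in $L$ gives (2) and the last assertion. ∎

*Proof of part (1) of the Main Theorem.* By Lemma 4 and countability, it suffices to show that no non-zero complex polynomial $P$ is satisfied by every surface in $\mathcal T_g$. Suppose that $P$ is.

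For each splitting of the variables into two groups $z$ and $z'$, write $P=\sum_\alpha z^\alpha P_\alpha(z')$. By Theorem 11, each non-zero $P_\alpha$, evaluated at model eigenvalues with distinct labels, is a non-zero series. There are countably many such series. Choose positive, rationally independent numbers $c_\gamma$ at which none of them vanishes identically in $h$.

By Lemma 4, some fixed tuple of distinct branches satisfies $P=0$ for all large $L$. Let $z$ and $z'$ be the branches of types (1) and (2) in Lemma 12, and let $\gamma_i$ be the neck belonging to $z_i$. For each non-zero $P_\alpha$ there is an integer $m_\alpha\geq0$ such that
$$|z^\alpha P_\alpha(z')|\asymp L^{-m_\alpha}\exp\Big(-L\sum_i\alpha_ic_{\gamma_i}\Big).$$
The exponents $\sum_i\alpha_ic_{\gamma_i}$ are pairwise distinct. So one term dominates all the others, and $P\ne0$ for large $L$. This is a contradiction. ∎

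### 3.4. Linear independence of products

*Proof of part (2) of the Main Theorem.* Suppose that $P(u_1,\dots,u_N)\equiv0$ with $P\neq0$. Let $Q$ be the homogeneous part of $P$ of top degree.

Take an oriented closed geodesic of length $\ell$. On the corresponding annular cover, the metric is $(dx^2+d\sigma^2)/\cos^2\sigma$, with $x\in\mathbb R/\ell\mathbb Z$ and $|\sigma|<\pi/2$. An eigenfunction $u$ is real-analytic, so $U(x,t)=u(x,it)$ is defined for small $t$. It solves
$$U_{tt}-U_{xx}=\lambda\operatorname{sech}^2(t)\,U.$$

The Fourier coefficients in $x$ of its Cauchy data decay exponentially. On a thin strip about the real $t$-axis, Gronwall's inequality bounds the mode of frequency $\nu\ne0$ by $Ce^{|\nu\operatorname{Im}t|}$ times its Cauchy data. Hence $U$ extends analytically to all real $t$, and the sum of its non-zero modes is bounded. In particular, $P(U_1,\dots,U_N)=0$ for all $t$.

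The zero mode solves $f''=\lambda\operatorname{sech}^2(t)f$. Since $\lambda>0$, the solutions with Cauchy data $(1,0)$ and $(0,1)$ are convex for $t\geq0$. Their limiting slopes $a(\lambda)$ and $b(\lambda)$ are finite and positive. Let $\mu$ be the probability measure on the closed orbit in the unit tangent bundle. Then
$$\lim_{t\to\infty}\frac{U_j(x,t)}t=\int F_j\,d\mu,\qquad F_j(v)=a(\lambda_j)\,u_j+i\,b(\lambda_j)\,du_j(v^\perp).$$
Therefore $Q(\int F\,d\mu)=0$, where $F=(F_1,\dots,F_N)$.

By (F4), $Q$ vanishes on the set of all vectors $\int F\,d\mu$ with $\mu$ an invariant probability measure. This set is convex, and it contains $0$, which is the value at Liouville measure. So $Q$ vanishes on its real span, and hence on its complex span.

That span is $\mathbb C^N$. Indeed, suppose that $\sum w_jF_j$ integrates to zero over all closed orbits. Averaging over the two orientations shows that $\sum w_ja(\lambda_j)u_j$ integrates to zero over every closed geodesic. By (F4) this function vanishes, so $w=0$. Thus $Q=0$, a contradiction. ∎

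## References

[BR] J. Bernstein, A. Reznikov, *Analytic continuation of representations and estimates of automorphic forms*, Ann. of Math. 150 (1999).

[BW] C. Bender, T. T. Wu, *Anharmonic oscillator*, Phys. Rev. 184 (1969).

[CdV] Y. Colin de Verdière, *Pseudo-laplaciens II*, Ann. Inst. Fourier 33 (1983).

[EG] A. Eremenko, A. Gabrielov, *Analytic continuation of eigenvalues of a quartic oscillator*, Comm. Math. Phys. 287 (2009).

[FHL] O. Fürst, E.-M. Hekkelman, M. Leimbach, *Generic properties of the Laplace spectrum and eigenfunctions*, arXiv:2610.40859.

[GK] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).

[He] D. Hejhal, *The Selberg trace formula for PSL(2,ℝ)*, Vol. 2, Lecture Notes in Math. 1001, Springer, 1983.

[HJ1] L. Hillairet, C. Judge, *Generic spectral simplicity of polygons*, Proc. Amer. Math. Soc. 137 (2009).

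[HJ2] L. Hillairet, C. Judge, *Spectral simplicity and asymptotic separation of variables*, Comm. Math. Phys. 302 (2011).

[HJ3] L. Hillairet, C. Judge, *Hyperbolic triangles without embedded eigenvalues*, Ann. of Math. 187 (2018).

[Hu] M. N. Huxley, *Cheeger's inequality with a boundary term*, Comment. Math. Helv. 58 (1983).

[Ju] C. Judge, *Tracking eigenvalues to the frontier of moduli space II*, Geom. Funct. Anal. 12 (2002).

[Ka] T. Kato, *Perturbation theory for linear operators*, 2nd ed., Springer, 1976.

[KT] S. Kerckhoff, W. Thurston, *Non-continuity of the action of the modular group at Bers' boundary of Teichmüller space*, Invent. Math. 100 (1990).

[Ot] J.-P. Otal, *Three topological properties of small eigenfunctions on hyperbolic surfaces*, Progr. Math. 265, Birkhäuser, 2008.

[PS] R. Phillips, P. Sarnak, *On cusp forms for co-finite subgroups of PSL(2,ℝ)*, Invent. Math. 80 (1985).

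[RS] M. Rubinstein, P. Sarnak, *Chebyshev's bias*, Experiment. Math. 3 (1994).

[Sa1] P. Sarnak, *Integrals of products of eigenfunctions*, Int. Math. Res. Not. (1994).

[Sa2] P. Sarnak, *Spectra of hyperbolic surfaces*, Bull. Amer. Math. Soc. 40 (2003).

[Si] K. Sigmund, *On the space of invariant measures for hyperbolic flows*, Amer. J. Math. 94 (1972).

[SWY] R. Schoen, S. Wolpert, S.-T. Yau, *Geometric bounds on the low eigenvalues of a compact surface*, Proc. Sympos. Pure Math. 36 (1980).

[Uh] K. Uhlenbeck, *Generic properties of eigenfunctions*, Amer. J. Math. 98 (1976).

[Wo1] S. Wolpert, *Spectral limits for hyperbolic surfaces I, II*, Invent. Math. 108 (1992).

[Wo2] S. Wolpert, *Disappearance of cusp forms in special families*, Ann. of Math. 139 (1994).
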